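# Homology of automorphism groups and the Hurewicz correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a strong type in a stable theory, and let $G$ be the automorphism group of the algebraic closure of an uncountable Morley sequence in $p$. We show that the abstract group $G$ is perfect and that the homotopy groups of the plus construction $\mathbf BG^+$ are the amalgamation groups $\Gamma_n$ of the infinite power of $p$. No amalgamation hypothesis is needed. In particular, the ordinary homology of $G$ detects $n$-uniqueness. For a large saturated model $M$ of a superstable theory, we identify the homology of $\operatorname{Aut}(M)$ with that of the category of models. For arbitrary theories we do so in degrees at most $2$.

---

Goodrick, Kim and Kolesnikov measure the failure of higher amalgamation for a strong type $p$ by homology groups $H_n(p)$. Their theorem in [GKK2] says that, if $p$ has $(\le n)$-uniqueness, then $H_n(p)$ is isomorphic to a certain profinite automorphism group $\Gamma_n(p)$. They name it after Hurewicz because the groups $\Gamma_n$ behave like homotopy groups. For the connection with definable groupoids, see [Hr] and [GKK1].

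We show that these invariants are determined by one abstract group, namely the automorphism group $G$ of the algebraic closure of a long Morley sequence. The groups $\Gamma_n(p^{(\omega)})$ are obtained from $G$ in the way that the higher $K$-groups of a ring are obtained from its general linear group (Theorem 2.1). The classical Hurewicz theorem then identifies the first nonzero homology group of $G$. Under the hypothesis of [GKK2], the group $H_n(G)$ is the inverse limit of the groups $H_n(p^{(k)})$.

Our second result, Theorem 2.3, concerns saturated models. Campion, Cousins and Ye [CCY] proved that the Lascar group is the fundamental group of the classifying space $|\mathrm{Mod}(T)|$ of the category of models. For superstable $T$, we show that this space is a plus construction of $\mathbf B\operatorname{Aut}(M)$. For arbitrary $T$, we show that the group of Lascar strong automorphisms is perfect, with Schur multiplier $\pi_2|\mathrm{Mod}(T)|$.

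The closest earlier results on homology that we know are those of de la Harpe and McDuff [HM], who proved that infinite symmetric and linear groups are acyclic, and Lascar's theorem [La] that $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$ is simple, hence perfect. The method of [HM] uses commuting copies of a subgroup. These are not available here, since automorphisms do not extend canonically to algebraic closures. Instead we prove that the diagonal $G\to G\times G$ is surjective on homology. We borrow stable systems from Shelah [Sh] and generic tuples of automorphisms from Lascar and Shelah [LS].

Section 2 states a technical lemma (Lemma 2.5) and derives Theorem 2.1 from it. The lemma is proved in Section 3, and Section 4 treats saturated models. Our arguments do not cover countable Morley sequences, or degrees above $2$ for saturated models of general unsuperstable theories.

## 1. Notation and preliminaries

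Throughout, $T=T^{eq}$ is complete and $[m]=\{1,\dots,m\}$. A family of maps indexed by a poset is *compatible* if the maps with larger indices extend those with smaller ones.

### 1.1. Amalgamation

Let $T$ be stable, let $B=\operatorname{acl}(B)$, and write $\overline c=\operatorname{acl}(Bc)$. For a type $q$ over $B$, possibly of an infinite tuple, $q^{(k)}$ is the type of a Morley sequence of length $k\le\omega$. Given $c_1,\dots,c_{n+1}\models q^{(n+1)}$, put
$$\partial(c_1\dots c_n)=\operatorname{dcl}\bigcup_{i\le n}\overline{c_1\dots\hat c_i\dots c_n},\qquad 
\widetilde{c_1\dots c_n}=\overline{c_1\dots c_n}\cap\operatorname{dcl}\bigcup_{i\le n}\overline{c_1\dots\hat c_i\dots c_{n+1}},$$
$$\Gamma_n(q)=\operatorname{Aut}\big(\widetilde{c_1\dots c_n}\,/\,\partial(c_1\dots c_n)\big).$$
By finite character, $\Gamma_n(q^{(\omega)})=\varprojlim_k\Gamma_n(q^{(k)})$.

The type $q$ has *$n$-uniqueness over $B$* if every compatible family of elementary maps $\overline{c_u}\to\overline{c_u}$ fixing $Bc_u$, for $u\subsetneq[n]$, has elementary union. Here $c_u=(c_i)_{i\in u}$. It has *$(\le n)$-uniqueness* if all its nonforking extensions to algebraically closed sets have $i$-uniqueness over their domains for all $i\le n$. These are equivalent forms of the definitions in [GKK2]. We use the groups $H_n(q)$ of that paper only through the following fact.

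**Fact 1.1** ([GKK2]; the statement on powers is quoted there from earlier work). *If a type $p$ of a finite tuple has $(\le n)$-uniqueness, then so does $p^{(k)}$ for each finite $k$, and $H_n(p^{(k)})\cong\Gamma_n(p^{(k)})$.*

### 1.2. Systems of elementary maps

Call an increasing family of sets $(A_u)_{u\subseteq[m]}$ a *Tarski–Vaught system* if the following holds for each $j\in[m]$. Whenever tuples $d_u\in A_u$ jointly satisfy a formula, so do some tuples $d'_u\in A_{u\setminus\{j\}}$, with $d'_u=d_u$ when $j\notin u$. The next lemma is essentially due to Shelah [Sh, XII, §2].

**Lemma 1.2.** *Let $T$ be stable, and let $(A_u)$ and $(A'_u)$ be Tarski–Vaught systems. Every compatible family of elementary bijections $\varphi_u:A_u\to A'_u$, for $u\subsetneq[m]$, has elementary union.*

*Proof.* We use induction on $m$, the case $m=1$ being trivial. The sets $A_u$ with $m\in u$ form a smaller system, so $\psi=\bigcup_{m\in u}\varphi_u$ is elementary. Let $D$ be its domain, and put $A=A_{[m-1]}$, $\varphi=\varphi_{[m-1]}$ and $E=\bigcup_{u\subsetneq[m-1]}A_u$. Then $\operatorname{tp}(D/A)$ is finitely satisfiable in $E$, and likewise in the second system.

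Let $a\in A$ and $d\in D$. Let $\delta(y)$ be a formula over $E$ defining the $\theta(x,y)$-type of $a$ over $E$. Finite satisfiability gives $\theta(a,d)\leftrightarrow\delta(d)$. For the same reason, $\theta(\varphi a,\psi d)\leftrightarrow(\varphi\delta)(\psi d)$. Since $\psi$ is elementary and agrees with $\varphi$ on $E$, the right-hand sides are equivalent. ∎

**Lemma 1.3.** *Let $T$ be stable and $C=\operatorname{acl}(C)$. Suppose that the global nonforking extension of $p\in S(C)$ is finitely satisfiable in $C$. If $I_0,\dots,I_m$ are disjoint subsets of a Morley sequence in $p$, then the sets $A_u=\operatorname{acl}(C\cup I_0\cup\bigcup_{i\in u}I_i)$ form a Tarski–Vaught system.*

*Proof.* For $u\ni j$, choose a formula witnessing that $d_u$ is algebraic, with boundedly many solutions for all values of its parameters. Conjoin these formulas with the given one, and quantify the variables $d_u$, $u\ni j$, existentially. The result is a formula satisfied by a tuple from $I_j$, with parameters in $A_{[m]\setminus\{j\}}$. It is therefore satisfied by a tuple from $C$, and the new witnesses are as required. ∎

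The hypothesis holds if $C$ is a model. It also holds if $p$ is the nonforking extension of a strong type of which $C$ contains an infinite Morley sequence.

### 1.3. Homology

All groups are discrete, and coefficients are integral unless stated otherwise. A group is *$n$-acyclic* if $H_i=0$ for $1\le i\le n$, and *acyclic* if this holds for all $n$. A map of spaces is *acyclic* if it induces homology isomorphisms for all local coefficient systems on its target. If $\mathbf BG$ has a homology isomorphism to a simply connected space, then $G$ is perfect and that space is Quillen's plus construction $\mathbf BG^+$.

We write $\|\mathcal X\|$ for the realization of a semisimplicial set or space, and $\|\mathcal X\|_{hH}$ for the Borel construction.

**Fact 1.4.** *Let $H$ act on a semisimplicial set $\mathcal X$, transitively on each (nonempty) $\mathcal X_m$, with stabilizer $S_m$. If every $S_m$ is $(k-1)$-acyclic, where $k\ge1$, then $H_k(S_0)\to H_k(\|\mathcal X\|_{hH})$ is surjective.*

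Indeed, in the spectral sequence with $E^1_{m,j}=H_j(S_m)$, the row $j=0$ computes the homology of a point, and the rows $0<j<k$ vanish.

## 2. Main results

**Theorem 2.1.** *Let $T$ be stable and $B=\operatorname{acl}(B)$. Let $p\in S(B)$ be a nonalgebraic type of a tuple of length at most $\lambda$, where $\lambda$ is infinite. Let $I$ be a Morley sequence in $p$ of cardinality $\kappa>\lambda$, and put $G=\operatorname{Aut}(\operatorname{acl}(BI)/B)$.*

1. *$G$ is perfect, and $\pi_n(\mathbf BG^+)\cong\Gamma_n(p^{(\omega)})$ for all $n\ge2$.*
2. *$G$ is $n$-acyclic if and only if $p^{(\omega)}$ has $i$-uniqueness over $B$ for all $i\le n+1$.*

**Corollary 2.2.** *If $p$ is the type of a finite tuple and has $(\le n)$-uniqueness, where $n\ge2$, then $G$ is $(n-1)$-acyclic and*
$$H_n(G)\cong\varprojlim_k\Gamma_n(p^{(k)})\cong\varprojlim_k H_n(p^{(k)}).$$

The transition maps in the last limit are transported along the isomorphisms of Fact 1.1. For $n=2$ the uniqueness hypothesis is automatic, so this computes the Schur multiplier of $G$ for every such $p$.

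**Theorem 2.3.** *Let $M$ be a saturated model of $T$ of cardinality $\kappa$, let $|T|\le\lambda<\kappa$, and let $N\prec M$ have cardinality at most $\lambda$.*

1. *If $T$ is superstable and $\lambda$-stable, then $\operatorname{Aut}(M/N)$ is acyclic, and there is an acyclic map $\mathbf B\operatorname{Aut}(M)\to|\mathrm{Mod}(T)|$.*
2. *If $T$ is arbitrary and $\kappa=\kappa^{<\kappa}$, then $\operatorname{Aut}(M/N)$ is $2$-acyclic. The group $\operatorname{Autf}(M)$ of Lascar strong automorphisms is perfect, and $H_2(\operatorname{Autf}(M))\cong\pi_2|\mathrm{Mod}(T)|$.*

For unstable $T$, the hypothesis $\kappa=\kappa^{<\kappa}$ follows from the existence of $M$.

The technical lemma concerns structures in which all amalgamation problems have unique solutions.

**Definition 2.4.** Let $\lambda<\kappa$ be infinite cardinals and let $M$ be a structure. A *frame* on $M$ consists of a set $X$ of cardinality $\kappa$ and substructures $M(Y)$, for $Y\subseteq X$, satisfying the conditions below. All isomorphisms between substructures are required to fix $M(\emptyset)$ pointwise.

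- **(F1)** $M(X)=M$, and $M(Y)$ is the union of the $M(s)$ for finite $s\subseteq Y$.
- **(F2)** For every automorphism $g$ and every finite $s$, there is $Y$ with $|Y|\le\lambda$ and $gM(s)\subseteq M(Y)$.
- **(F3)** Let $m\ge1$. Let $Y_0,\dots,Y_m$ be disjoint subsets of $X$, and let $Y'_0,\dots,Y'_m$ be disjoint subsets with $|Y'_i|=|Y_i|$. For $u\subseteq[m]$ put $M_u=M(Y_0\cup\bigcup_{i\in u}Y_i)$, and define $M'_u$ similarly. Then every compatible family of isomorphisms $M_u\to M'_u$, for $u\subsetneq[m]$, extends to an isomorphism $M_{[m]}\to M'_{[m]}$.

**Lemma 2.5.** *If $M$ has a frame, then $\operatorname{Aut}(M/M(\emptyset))$ is acyclic.*

In applications we name all formulas by predicates, so that isomorphisms are elementary bijections.

**Proposition 2.6.** *In the setting of Theorem 2.1, suppose that the global nonforking extension of $p$ is finitely satisfiable in $B$. Then $G$ is acyclic.*

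*Proof.* Put $M(Y)=\operatorname{acl}(BY)$ for $Y\subseteq I$. Conditions (F1) and (F2) are clear, and (F3) for $m=1$ is stationarity. For $m\ge2$, the union of the given maps is elementary by Lemmas 1.2 and 1.3, and it extends to the algebraic closure. Now apply Lemma 2.5. ∎

For example, $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$ is acyclic. Hence $\operatorname{Aut}(\mathbb C)$ has the same homology as the abstract group $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$.

We now prove Theorem 2.1. Put $M=\operatorname{acl}(BI)$.

Expand the monster model by a linear order on each sort. By Ramsey's theorem and compactness, there is a Morley sequence $J_0,J_1,\dots$ in $p^{(\omega)}$ that is indiscernible over $B$ in the expansion. Put
$$A_m=\overline{J_0\dots J_m},\qquad \Pi_m=\operatorname{Aut}(A_m/BJ_0\dots J_m),$$
both computed in the original language. In the expansion, $A_m$ lies in the definable closure of $BJ_0\dots J_m$. So increasing injections of indices induce elementary maps $A_l\to A_m$, functorially. Restriction along these maps makes $\Pi_\bullet$ a semisimplicial group. Let $\mathsf S=\|\mathbf B\Pi_\bullet\|$.

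**Lemma 2.7.** *The spaces $\mathbf BG$ and $\mathsf S$ are related by a homology isomorphism $\mathbf BG\to\mathsf S$.*

*Proof.* Call a $B$-independent set of realizations of $p$ a *basis* if its algebraic closure over $B$ is $M$. Since $\kappa>\lambda$, all bases have cardinality $\kappa$. Let $\mathcal Y_m$ be the set of $(m+1)$-tuples of disjoint injective $\omega$-sequences whose union is contained in a basis.

We first show that $\|\mathcal Y\|$ is contractible. Take finitely many simplices, contained in bases $I_1,\dots,I_r$. Closing off in $\omega$ steps, find subsets $I'\subseteq I$ and $I'_j\subseteq I_j$ of cardinality $\lambda$, all with the same algebraic closure over $B$, such that $I'_j$ contains the $j$th simplex. Each $I'_j\cup(I\setminus I')$ is a basis. So any injective $\omega$-sequence from $I\setminus I'$ is a common cone point for the given simplices.

Let $\widetilde{\mathcal Y}_m$ be the set of elementary maps $e:A_m\to M$ over $B$ with $e(J_0,\dots,J_m)\in\mathcal Y_m$. The group $\Pi_m$ acts freely on this set, with quotient $\mathcal Y_m$. By stationarity, $G$ acts on it transitively. The stabilizer $\operatorname{Aut}(M/e(A_m))$ is acyclic by Proposition 2.6, since $e(A_m)$ contains an infinite Morley sequence in $p$.

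Consider the semisimplicial space
$$W_m=(\widetilde{\mathcal Y}_m\times EG\times E\Pi_m)/(G\times\Pi_m).$$
Its projection to $\mathcal Y_m\times_GEG$ is an equivalence in each degree, so $\|W\|\simeq\mathbf BG$. Its projection to $\mathbf B\Pi_m$ is a bundle with acyclic fibre. Hence $\|W\|\to\mathsf S$ is a homology isomorphism. ∎

**Lemma 2.8.** *Every horn in $\Pi_\bullet$ has a filler.*

*Proof.* In dimension $1$ this is stationarity. In dimension $m\ge2$, a horn is a compatible family of automorphisms of the faces of $A_m$ that contain a given $J_i$. Their common restriction to $C=\overline{J_i}$ extends, by stationarity, to an element of $\Pi_m$. After dividing by that element, we may assume that they fix $C$ pointwise. Their union is then elementary by Lemmas 1.2 and 1.3, applied over $C$, and it extends to $A_m$. ∎

**Lemma 2.9.** *The space $\mathsf S$ is simply connected, and $\pi_n(\mathsf S)\cong\Gamma_n(p^{(\omega)})$ for $n\ge2$.*

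*Proof.* A semisimplicial set with all horn fillers admits degeneracies [RS], and these may be prescribed on a simplicial subset [St, §2]. Choose degeneracies on $\Pi_\bullet$ for which the identity elements form a simplicial point.

Put
$$\mathcal Z_m=\{g\in\Pi_m: d_ig=1\text{ for all }i\},\qquad \mathcal B_m=\{d_{m+1}h: h\in\Pi_{m+1},\ d_ih=1\text{ for }i\le m\},$$
with $\mathcal Z_0=\Pi_0$. The usual description of the homotopy groups of a Kan complex uses only faces and the base point. It identifies $\pi_m\|\Pi_\bullet\|$ with $\mathcal Z_m$ modulo homotopy. The homotopy relation is a subgroup of $\mathcal Z_m^2$, so it is congruence modulo $\mathcal B_m$. For $m\ge1$, the group laws agree by the Eckmann–Hilton argument. Thus $\pi_m\|\Pi_\bullet\|=\mathcal Z_m/\mathcal B_m$.

For $m=0$ this quotient is trivial by stationarity. For $m\ge1$ we have $\mathcal Z_m=\operatorname{Aut}(A_m/\partial(J_0\dots J_m))$. An element of $\mathcal Z_m$ lies in $\mathcal B_m$ exactly when its union with the identity on the other faces of $A_{m+1}$ is elementary. By the Galois correspondence in $T^{eq}$, this means that it fixes $\widetilde{J_0\dots J_m}$. Hence $\mathcal Z_m/\mathcal B_m\cong\Gamma_{m+1}(p^{(\omega)})$.

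Finally, $\mathsf S$ is the realization of the simplicial space $q\mapsto\|\Pi_\bullet^q\|$. Since $\Pi_\bullet$ admits degeneracies, the maps $\|\Pi^q_\bullet\|\to\|\Pi_\bullet\|^q$ are equivalences, including for $q=0$. Since $\|\Pi_\bullet\|$ is connected, Segal's theorem [Se, Proposition 1.5] gives $\Omega\mathsf S\simeq\|\Pi_\bullet\|$. ∎

*Proof of Theorem 2.1 and Corollary 2.2.* Part (1) follows from Lemmas 2.7 and 2.9.

For (2), take a compatible family of automorphisms of the faces of $A_m$, where $m\ge2$. By Lemma 2.8, we may divide it by an element of $\Pi_m$ so that it is trivial on every face but the last. On that face it is an element of $\mathcal Z_{m-1}$, and every element of $\mathcal Z_{m-1}$ arises in this way. The family has elementary union exactly when this element lies in $\mathcal B_{m-1}$. So $(m+1)$-uniqueness of $p^{(\omega)}$ over $B$ is equivalent to $\pi_m(\mathsf S)=0$. Since $2$-uniqueness always holds, the Hurewicz theorem gives (2).

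Under the hypothesis of the corollary, Fact 1.1 and finite character show that $p^{(\omega)}$ has $i$-uniqueness over $B$ for $i\le n$. So $\mathsf S$ is $(n-1)$-connected, and $H_n(G)\cong\pi_n(\mathsf S)\cong\varprojlim_k\Gamma_n(p^{(k)})$. ∎

## 3. Proof of Lemma 2.5

Fix a structure $M$ with a frame, and put $G=\operatorname{Aut}(M/M(\emptyset))$. An isomorphism $M(Y)\to M(Y')$ *covers* a bijection $\pi:Y\to Y'$ if it maps $M(s)$ onto $M(\pi s)$ for every finite $s\subseteq Y$.

### 3.1. Free actions

A *free action* of a group $\Lambda$ on the frame consists of a homomorphism $\Lambda\to G$ and a free action on $X$, such that each element of $\Lambda$ covers its own permutation of $X$. In this subsection $\Lambda$ is countable and torsion-free. It therefore acts freely on the nonempty finite subsets of $X$.

**Lemma 3.1.** *Suppose two free actions of $\Lambda$ are given. Let $Y_0,\dots,Y_m,Z$ be disjoint sets invariant under the first, and $Y'_0,\dots,Y'_m,Z'$ disjoint sets invariant under the second, where $m\ge0$ and $|Y_i|=|Y'_i|$. Let $\pi:Z\to Z'$ be an equivariant bijection. For $u\subseteq[m]$ and finite $t\subseteq Z$, put*
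$$M_{u,t}=M\Big(Y_0\cup\bigcup_{i\in u}Y_i\cup t\Big),\qquad M'_{u,t}=M\Big(Y'_0\cup\bigcup_{i\in u}Y'_i\cup\pi t\Big).$$
*Let $\Delta$ be an invariant, downward closed set of pairs $(u,t)$ containing all the pairs $(u,\emptyset)$. Then every compatible equivariant family of isomorphisms $\varphi_{u,t}:M_{u,t}\to M'_{u,t}$ indexed by $\Delta$ extends to such a family indexed by all pairs.*

*Proof.* Use induction on $|u|+|t|$. A pair outside $\Delta$ has $t\ne\emptyset$, so its stabilizer is trivial. For one pair in each orbit, apply (F3) with base $Y_0$ and with the blocks $Y_i$ ($i\in u$) and $\{z\}$ ($z\in t$). Then put $\varphi_{u,\gamma t}=\gamma\varphi_{u,t}\gamma^{-1}$. ∎

Taking $m=0$ and $Y_0=\emptyset$ gives two consequences.

- **(a)** An isomorphism covering a bijection $\pi$ extends to one covering any given bijection that extends $\pi$.
- **(b)** Any two free actions of $\Lambda$ are conjugate in $G$, since each has $\kappa$ orbits on $X$.

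**Lemma 3.2.** *The expansion of $M$ by a free action of $\Lambda$ has a frame. Hence the centralizer of $\Lambda$ in $G$ is again a group of the kind considered in Lemma 2.5.*

*Proof.* Use the index set $X/\Lambda$ and the substructures $M(Y)$ with $Y$ invariant. Conditions (F1) and (F2) hold because $\Lambda$ is countable.

For (F3), Lemma 3.1 gives an equivariant isomorphism $M_{[m]}\to M'_{[m]}$ taking each $M_u$ onto $M'_u$. So we may assume $Y'_i=Y_i$. It suffices to prove the following claim.

*If $\varphi$ is an equivariant automorphism of $M_u$ which is the identity on $M_v$ for all $v\subsetneq u$, then $\varphi$ extends to an equivariant automorphism of $M_{[m]}$ which preserves every $M_v$ and is the identity on $M_v$ whenever $v\not\supseteq u$.*

Indeed, dividing by such extensions, in order of increasing $|u|$, reduces any compatible family to the identity.

To prove the claim, suppose we have an extension $\psi$ to $M_w$ with these properties for all $v\subseteq w$, where $w\supseteq u$. Let $j\notin w$. Apply Lemma 3.1 to the blocks $Y_i$ ($i\in w$), with $Z=Y_j$ and $\pi=\mathrm{id}$. Let $\Delta$ consist of the pairs $(v,t)$ with $t=\emptyset$ or $v\not\supseteq u$. Use $\psi$ when $t=\emptyset$, and the identity when $v\not\supseteq u$. The union of the resulting maps is the required extension to $M_{w\cup\{j\}}$. ∎

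### 3.2. Free tuples

**Definition 3.3.** A tuple $(g_0,\dots,g_n)\in G^{n+1}$ is *free* if there are $e,e'\in G$ and permutations $\pi_i$ of $X$ such that:

- $e'^{-1}g_ie$ covers $\pi_i$ for each $i$;
- the bipartite multigraph on two copies of $X$, with an edge from $x$ to $\pi_ix$ for each $x$ and each $i$, is a forest.

The free tuples form a semisimplicial set $\mathcal F$. The group $G\times G$ acts on it by $(a,b)\cdot(g_i)=(ag_ib^{-1})$.

Every orbit contains a tuple $(1,\sigma_1,\dots,\sigma_n)$ in which $\sigma_i$ covers $\pi_0^{-1}\pi_i$. Contracting the $\pi_0$-edges shows that the Schreier graph of these permutations is a forest. So the $\sigma_i$ define a free action of the free group $F_n$.

By (b), the action on $\mathcal F_n$ is therefore transitive. The stabilizer of $(1,\sigma_1,\dots,\sigma_n)$ is the centralizer of the $\sigma_i$, embedded diagonally. In particular, the stabilizer of the vertex $(1)$ is the diagonal copy of $G$.

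Let $V$ be a finite set. A *pattern* is a sequence $(a_i,v_i,b_i)_{i\le n}$, where $a_i,b_i\in G$ and the $v_i$ are distinct elements of $V$.

**Lemma 3.4.** *Given finitely many patterns, there are $h_v\in G$ ($v\in V$) such that $(a_ih_{v_i}b_i)_{i\le n}$ is free for each of them.*

*Proof.* We will use the following consequence of (F2), obtained by closing off in $\omega$ steps.

> $(*)$ Let $\lambda\le\mu<\kappa$, let $w_1,\dots,w_r\in G$, and let $|Y_j|\le\mu$. Then there are $Y_j^+\supseteq Y_j$ with $|Y_j^+\setminus Y_j|=\mu$ such that $w_jM(Y_j^+)$ does not depend on $j$.

A *chart* is the restriction of an element of $G$ to some $M(Y)$ with $|Y|<\kappa$. Add the patterns $(1,v,1)$, for $v\in V$, to the list.

We construct increasing partial isomorphisms $h_v$. For each pattern we also construct charts $e$ on $M(Y)$ and $e'$ on $M(Y')$, and injections $\pi_i:D_i\to Y'$ with $D_i\subseteq Y$. Writing $f_i=a_ih_{v_i}b_i$, we maintain three conditions.

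1. The map $f_i$ has domain $eM(D_i)$ and range $e'M(\pi_iD_i)$, and $k_i=e'^{-1}f_ie$ covers $\pi_i$.
2. The multigraph on $Y\sqcup Y'$ defined by the $\pi_i$ is a forest.
3. The cardinality $|D_i|$ depends only on $v_i$, and not on the pattern.

Initially all the index sets are empty, and $h_v$ is the identity on $M(\emptyset)$.

*The forward move at $v$.* Suppose all the index sets have cardinality at most $\mu$, where $\lambda\le\mu<\kappa$. Let $\tau$ range over the patterns in which $v$ occurs, and let $\tau=0$ be the pattern $(1,v,1)$. Since $v$ occurs only once in $\tau$, we replace the corresponding subscript $i$ by $\tau$.

By $(*)$, extend each $e_\tau$ to a chart $e^+_\tau$ on some $M(Y^+_\tau)$, with $|Y^+_\tau\setminus Y_\tau|=\mu$, so that
$$b_\tau e^+_\tau M(Y^+_\tau)=M(X_v)\quad\text{for all }\tau.$$
Here $X_v\subseteq X$ contains any prescribed point, and it extends the set $X_v$ of the preceding forward move at $v$ by $\mu$ new points.

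Next choose $w_\tau\in G$ extending $a_\tau^{-1}e'_\tau$. By $(*)$, choose $U_\tau\supseteq Y'_\tau$ with $|U_\tau\setminus Y'_\tau|=\mu$ so that $w_\tau M(U_\tau)$ does not depend on $\tau$. Put $E_\tau=\pi_\tau D_\tau$. Then $w_\tau M(E_\tau)$ is the range of $h_v$ for every $\tau$.

Take a set $Z\subseteq X$ of cardinality $\mu$ disjoint from all the $U_\tau$. Extend $\pi_\tau$ to a bijection $\pi^+_\tau:Y^+_\tau\to E_\tau\cup Z$. By (a), extend $k_\tau$ to an isomorphism $k^+_\tau$ covering $\pi_\tau^+$. Define
$$h_v^+=w_0k_0^+(e_0^+)^{-1}.$$
This map extends $h_v$ and has domain $M(X_v)$.

It remains to extend the charts $e'_\tau$. Consider the isomorphisms
$$w_0^{-1}w_\tau:M(U_\tau)\to M(U_0),$$
$$w_0^{-1}h_v^+b_\tau e_\tau^+(k_\tau^+)^{-1}:M(E_\tau\cup Z)\to M(E_0\cup Z).$$
By condition 1 they agree on $M(E_\tau)$ and map it onto $M(E_0)$. By condition 3, $|E_\tau|=|E_0|$. Applying (F3), first with $m=2$ and then with $m=1$, we obtain a common extension $\gamma_\tau\in G$.

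Let $e'^+_\tau$ be the restriction of $a_\tau w_0\gamma_\tau$ to $M(Y'_\tau\cup Z)$. It extends $e'_\tau$, and
$$e'^+_\tau k^+_\tau=a_\tau h^+_vb_\tau e^+_\tau.$$
So condition 1 holds with $D_\tau^+=Y_\tau^+$, and so does condition 3. Each new edge ends at its own new vertex in $Z$, so condition 2 is preserved.

*The recursion.* The backward move at $v$ is the same construction applied to the inverse maps. It makes the range of $h_v$ equal to some $M(X'_v)$. In round $\xi<\kappa$, make both moves at every $v$, with $\mu=\lambda+|\xi|$, and put the $\xi$th point of $X$ into $X_v$ and $X'_v$.

At a limit $\delta<\kappa$, take unions. For each pattern, $b_0e$ is then an isomorphism $M(Y)\to M(X_{v_0})$, and both index sets have cardinality $\lambda+|\delta|$. By (F3) with $m=1$, the map $e$ is a chart. The same applies to $e'$. Conditions 1–3 pass to the union.

After $\kappa$ rounds, every $h_v$ is an automorphism. For each pattern, $e$ and $e'$ are onto $M$, and every $\pi_i$ is a bijection $Y\to Y'$. Reindexing $Y$ and $Y'$ by $X$, using (a), shows that $(f_i)$ is free. ∎

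### 3.3. Proof of Lemma 2.5

We prove that $H_k(G)=0$ by induction on $k\ge1$, simultaneously for all structures with frames.

By Lemma 3.4, each $\mathcal F_n$ is nonempty. By Lemma 3.2 and the induction hypothesis, all stabilizers for the action of $G\times G$ on $\mathcal F$ are $(k-1)$-acyclic. By Fact 1.4, the diagonal copy of $G$ therefore surjects onto $H_k(\|\mathcal F\|_{h(G\times G)})$.

We claim that $\|\mathcal F\|_{h(G\times G)}\to\mathbf B(G\times G)$ is surjective on homology. Any homology class of the target is carried by a finite simplicial complex $K$ with a principal $(G\times G)$-bundle $\widetilde K$. Order the vertices of $K$, and choose a lift $\tilde v$ of each vertex $v$. Each simplex of $K$ has a lift with vertices $(a_i,b_i^{-1})\tilde v_i$, and this defines a pattern.

Choose the $h_v$ for these patterns by Lemma 3.4. Then $\tilde v\mapsto h_v$ extends to an equivariant map $\widetilde K\to\|\mathcal F\|$. So the classifying map of $\widetilde K$ lifts to the Borel construction, which proves the claim.

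Thus the diagonal $\Delta_*:H_k(G)\to H_k(G\times G)$ is surjective. Given $z\in H_k(G)$, write its image under $g\mapsto(g,1)$ as $\Delta_*z'$. The first projection gives $z'=z$, and the second gives $z'=0$. Hence $z=0$. ∎

## 4. Saturated models

We prove the assertions of Theorem 2.3 about $\operatorname{Aut}(M/N)$ in Sections 4.1 and 4.2. The remaining assertions are deduced in Section 4.3.

### 4.1. Superstable theories

Let $X=\kappa$, and enumerate its finite subsets compatibly with inclusion. Put $M_\emptyset=N$ and $M_{<s}=\bigcup_{t\subsetneq s}M_t$. For $s\ne\emptyset$, choose a model $M_s\supseteq M_{<s}$ of cardinality $\lambda$ such that:

- $M_s$ is saturated in the language with constants for $M_{<s}$;
- $M_s$ is independent from the earlier models over $M_{<s}$.

This is possible by $\lambda$-stability.

We use two facts about such *stable systems* [Sh, XII, §2]. First, $M_s$ is independent from $\bigcup_{t\not\supseteq s}M_t$ over $M_{<s}$. Second, given $Y\subseteq X$, a formula satisfied by tuples $d_l\in M_{s_l}$ is also satisfied by tuples $d'_l\in M_{s_l\cap Y}$, with $d'_l=d_l$ whenever $s_l\subseteq Y$.

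Put $M(Y)=\bigcup_{s\subseteq Y}M_s$. Then (F1) and (F2) hold for the model $M(X)$. By the second fact, the families $(M_u)$ occurring in (F3) are Tarski–Vaught systems. In checking (F3) we may assume that $Y_1,\dots,Y_m$ are nonempty.

**Lemma 4.1.** *Put $Y=Y_0\cup\dots\cup Y_m$, $\mu=\lambda+|Y|$ and $D=\bigcup_{u\subsetneq[m]}M_u$. Then $M(Y)$ realizes every type over $DC$, whenever $C\subseteq M(Y)$ and $|C|<\mu$.*

*Proof.* If $Y$ is finite, this follows from $D\subseteq M_{<Y}$.

Otherwise, extend the given type to a type $q$ over $M(Y)$. By superstability, $q$ does not fork over $M_s$ for some finite $s\subseteq Y$. We may assume that $s$ meets each of $Y_1,\dots,Y_m$. Take $x\in Y\setminus s$ and put $t=s\cup\{x\}$.

The model $M_t$ contains a Morley sequence of length $\lambda$ in $q$ over $M_{<t}$. Since $M_t$ is independent from $D$ over $M_{<t}$, this is also a Morley sequence over $DM_s$.

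If $\mu=\lambda$, superstability implies that some member of the sequence is independent from $C$ over $DM_s$. That member realizes the given type. If $\mu>\lambda$, then $C\subseteq M(Y')$ for some $Y'$ with $|Y'|<\mu$. Choose $x\notin Y'$. Then $M_t$ is independent from $DC$ over $M_{<t}$, so any member will do. ∎

Now (F3) follows from Lemmas 1.2 and 4.1 by a back-and-forth argument. Lemma 4.1, with $m=1$, $Y_0=\emptyset$ and $Y_1=X$, also shows that $M(X)$ is saturated over $N$. Hence $M(X)\cong M$ over $N$, and $\operatorname{Aut}(M/N)$ is acyclic by Lemma 2.5.

### 4.2. Arbitrary theories

Assume that $\kappa=\kappa^{<\kappa}$ and, without loss of generality, that $T$ eliminates quantifiers. *Small* means of cardinality less than $\kappa$. Let $N\prec M$ be small, and put $G=\operatorname{Aut}(M/N)$.

For a finitely generated group $\Lambda$, a *$\Lambda$-model* is a model of $T$ with an action of $\Lambda$. These form an inductive elementary class. So existentially closed (e.c.) $\Lambda$-models exist, are closed under unions of chains, and are amalgamation bases.

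Following [LS], call an action of $\Lambda$ on $M$ *generic* if:

- every small set lies in a small e.c. $\Lambda$-submodel;
- every small extension of a small e.c. $\Lambda$-submodel embeds equivariantly in $M$ over that submodel.

The usual chain and back-and-forth arguments give the following.

- **(G1)** Every action on a small $A\prec M$ extends to a generic action on $M$.
- **(G2)** Two generic actions that agree on a small e.c. submodel $A$ are conjugate under $\operatorname{Aut}(M/A)$.

Call a homomorphism $\Lambda_0\to\Lambda$ *flexible* if, whenever $\Lambda$ acts on a small $A\prec M$, every compatible action of $\Lambda_0$ on $M$ comes from an action of $\Lambda$ on $M$ extending the one on $A$. The inclusion of a free factor in a free group is flexible.

**Lemma 4.2.** *Restriction along a flexible homomorphism preserves small e.c. models and generic actions.*

*Proof.* By (G1) and flexibility, every small $\Lambda_0$-extension of a small $\Lambda$-model $A$ lies in a small $\Lambda$-extension of $A$. This gives the first assertion.

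For the second, let $A'$ be a small extension of a small e.c. $\Lambda_0$-submodel $A_0$ of $M$. Choose a small e.c. $\Lambda$-submodel $A\supseteq A_0$. Amalgamate $A'$ with $A$ over $A_0$, enlarge the result to a $\Lambda$-extension of $A$, and embed it in $M$ over $A$. ∎

**Lemma 4.3.** *Let $A\prec M$ be small, and let $h_v\in\operatorname{Aut}(A)$ for $v$ in a finite set. Consider finitely many sequences $(g_i,v_i)_{i\le r}$, in each of which the $v_i$ are distinct and the $g_i\in\operatorname{Aut}(M)$ preserve $A$. The $h_v$ extend to $M$ so that, for each sequence and with $f_i=g_ih_{v_i}$, the tuple $(f_0^{-1}f_1,\dots,f_0^{-1}f_r)$ is a generic action of $F_r$.*

*Proof.* We define the $h_v$ on a continuous chain of small models invariant under all the $g_i$. Suppose we are given one of the sequences and a small extension $(A',\sigma_1,\dots,\sigma_r)$ of the corresponding $F_r$-model at the current stage.

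Embed $A'$ in $M$ over the current model. Extend $h_{v_0}$ arbitrarily to $M$, and put $h_{v_i}=g_i^{-1}f_0\sigma_i$ on $A'$ for $i\ge1$. Extend all the $h_v$ to $M$. Then restrict them to a small model that is invariant under all the maps involved and contains $A'$ and any prescribed element.

We can realize e.c. extensions in this way cofinally often. We can also realize any small extension of an e.c. submodel, by first amalgamating it with the current model. There are only $\kappa$ such tasks up to isomorphism, so all can be carried out. ∎

A *filling* of an automorphism $\sigma$ is a tuple $(a_i,b_i)_{i=1,2,3}$ of automorphisms with $\sigma=[a_1,b_1][a_2,b_2][a_3,b_3]$, where $[a,b]=aba^{-1}b^{-1}$.

**Lemma 4.4.** *If $\sigma\in\operatorname{Aut}(M)$ preserves a small model $A\prec M$, then every filling of $\sigma|A$ extends to a filling of $\sigma$. In particular, $G$ is perfect.*

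*Proof.* Let $A_i$ be a small e.c. extension of the $F_2$-model $(A,a_i,b_i)$, and let $c_i=[a_i,b_i]\in\operatorname{Aut}(A_i)$.

*Step 1.* For any placement of $A_i$ in $M$ over $A$, every extension $c$ of $c_i$ to $M$ is a commutator of extensions of $a_i$ and $b_i$.

Apply Lemma 4.3 with two unknowns, equal to $1$ and $a_i$ on $A_i$. Taking $a=h_1h_0^{-1}$, we obtain an extension $a$ of $a_i$ such that both $a$ and $c^{-1}a$ are generic. On $A_i$ we have $c^{-1}a=b_ia_ib_i^{-1}$, and $A_i$ is e.c. for $a_i$ by Lemma 4.2. By (G2), some extension $b$ of $b_i$ satisfies $c^{-1}a=bab^{-1}$. That is, $c=[a,b]$.

*Step 2.* We place the $A_i$ in $M$ so that $\sigma$ is a product of extensions of $c_1,c_2,c_3$.

Place $A_2$ arbitrarily, and enumerate it as $e$. Let $q$ be a global coheir of $\operatorname{tp}(e/A)$. Let $q'$ be the image of $q$ under an automorphism extending $c_2|A$; by invariance, it does not depend on that automorphism. Place $A_3$ so that $e\models q|A_3$, and place $A_1$ so that $c_2(e)\models q'|A_1$.

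Extend $c_1$ and $c_3$ to $M$, and put $d=c_1^{-1}\sigma c_3^{-1}$. Then $d|A=c_2|A$. Choose $e'$ in $M$ realizing $q$ over $A_3\cup d^{-1}A_1$. Then $de'\models q'|A_1$. So there are $u_3\in\operatorname{Aut}(M/A_3)$ and $u_1\in\operatorname{Aut}(M/A_1)$ with $u_3e'=e$ and $u_1c_2(e)=de'$. Now
$$\sigma=(c_1u_1)\,(u_1^{-1}du_3^{-1})\,(u_3c_3),$$
and the three factors extend $c_1$, $c_2$ and $c_3$ respectively. Apply Step 1 to each. ∎

Let $\Lambda$ be the group generated by $x$, $y$ and six $6$-tuples. Its relations say that each of $x$, $y$ and $xy$ is filled by two of these tuples. Let $\Sigma$ be the group presented by two $6$-tuples filling the same element.

By Lemma 4.4, the natural maps to $\Lambda$ from the following groups are flexible: $\langle x,y\rangle$; the cyclic groups $\langle x\rangle$, $\langle y\rangle$ and $\langle xy\rangle$; the six copies of $F_6$; and the three copies of $\Sigma$.

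Choose a small e.c. extension $N'\prec M$ of the trivial action of $\Lambda$ on $N$. Extend it to a generic action $\rho$ on $M$, and put $U=\operatorname{Aut}(M/N')$. For $\sigma\in\{x,y,xy\}$, let $\mathcal C_\sigma\subseteq G$ be the set of generic automorphisms agreeing with $\rho(\sigma)$ on $N'$. By Lemma 4.2 and (G2), this is the $U$-conjugacy class of $\rho(\sigma)$.

**Lemma 4.5.** *If $\tau\in U$ commutes with $s\in\mathcal C_\sigma$, then their lifts commute in every central extension of $G$.*

*Proof.* We may assume that $s=\rho(\sigma)$. Let $r_0$ and $r_1$ be the two fillings of $s$ given by $\rho$. Then $r_0'=\tau r_0\tau^{-1}$ is another filling of $s$. Both $r_0$ and $r'_0$ are generic actions of $F_6$, and they agree on $N'$.

We construct a filling $r$ of $s$, equal to $r_1$ on $N'$, such that both $(r_0,r)$ and $(r'_0,r)$ are generic actions of $\Sigma$. We define $r$ on a continuous chain of small models $A\supseteq N'$ that are $\tau$-invariant and e.c. for $r_0$. They are then e.c. for $r'_0$ as well.

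Suppose we are given a small $\Sigma$-extension of $(A,r_0,r)$. By genericity of $r_0$, it embeds in $M$ over $A$, equivariantly for the first filling. Transport its second filling to the image, and extend this to a filling of $s$ on $M$ by Lemma 4.4. Then restrict to a small model of the required kind containing the image and any prescribed element. The same works for $r'_0$. The bookkeeping is as in Lemma 4.3.

By (G2), some $\beta\in U$ conjugates $(r_0,r)$ to $(r'_0,r)$. Thus $\beta$ centralizes $r$, and $\beta^{-1}\tau$ centralizes $r_0$. Both fillings consist of elements of $G$. In a central extension, a lift of an element centralizing $a$ and $b$ commutes with the lifts of $[a,b]$. So the lifts of $\beta$ and of $\beta^{-1}\tau$ commute with those of $s$. ∎

**Lemma 4.6.** *The map $H_2(U)\to H_2(G)$ is zero.*

*Proof.* Let $\widehat G$ be a central extension of $G$ by $\mathbb Q/\mathbb Z$. Lift $\rho(x)$ and $\rho(y)$, and lift $\rho(xy)$ by the product of these lifts. By Lemma 4.5, the three lifts extend to sections $\ell_\sigma:\mathcal C_\sigma\to\widehat G$ that are equivariant for conjugation by $U$. By (G2),
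$$\ell_x(s)\,\ell_y(t)=\ell_{xy}(st)$$
for every generic pair $(s,t)$ agreeing with $(\rho(x),\rho(y))$ on $N'$.

Represent a class in $H_2(U)$ by a triangulated closed oriented surface with a $U$-valued cocycle $(g_{vw})$. After barycentric subdivision, we may assume that the vertices are coloured $0,1,2$, with all three colours occurring on each triangle. On $N'$, let $h_v$ be $1$, $\rho(x)$ or $\rho(xy)$, according to the colour of $v$.

By Lemma 4.3, the $h_v$ extend to elements of $G$ such that the pair
$$(h_u^{-1}g_{uv}h_v,\ h_v^{-1}g_{vw}h_w)$$
is generic for every triangle $(u,v,w)$ listed in order of colour. The cocycle $(h_v^{-1}g_{vw}h_w)$ represents the same class in $H_2(G)$, and the sections $\ell_\sigma$ lift it to a cocycle with values in $\widehat G$.

Hence every element of $H^2(G;\mathbb Q/\mathbb Z)=\operatorname{Hom}(H_2(G),\mathbb Q/\mathbb Z)$ vanishes on the image of $H_2(U)$. That image is therefore zero. ∎

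**Lemma 4.7.** *The map $H_2(U)\to H_2(G)$ is surjective.*

*Proof.* Choose an ultrafilter $\mathcal U$ such that $N'$ embeds in $N^{\mathcal U}$ over $N$. Put $N_{-1}=N$ and $N_0=N'\prec N^{\mathcal U}$, and let $\delta_0:N_{-1}\to N_0$ be the inclusion.

Inductively, we choose small models $N_{m+1}\prec N_m^{\mathcal U}$ and maps $\delta_i:N_m\to N_{m+1}$ for $i\le m+1$. The map $\delta_{m+1}$ is the diagonal embedding. For $i\le m$, the map $\delta_i$ is the restriction to $N_m\subseteq N_{m-1}^{\mathcal U}$ of the ultrapower of the previous $\delta_i$. We take $N_{m+1}$ large enough to contain all the images.

The elementary embeddings $N_m\to M$ over $N$ form a semisimplicial set $\mathcal X$, and $G$ acts transitively in each degree. Suppose finitely many simplices $s$ have their images in a small $A\prec M$. The maps $s^{\mathcal U}:N_{m+1}\to A^{\mathcal U}$ form a cone on them. A small submodel of $A^{\mathcal U}$ containing $A$ and all these images embeds in $M$ over $A$. Thus $\|\mathcal X\|$ is contractible.

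The stabilizers are perfect by Lemma 4.4, and $U$ is a vertex stabilizer. Now apply Fact 1.4. ∎

Lemmas 4.4, 4.6 and 4.7 show that $\operatorname{Aut}(M/N)$ is $2$-acyclic.

### 4.3. Proof of Theorem 2.3

Let $\mathcal C$ be the category of models of cardinality at most $\lambda$, with elementary embeddings. By [CCY], $|\mathcal C|\simeq|\mathrm{Mod}(T)|$.

Let $\mathcal D$ be the category whose objects are the elementary embeddings $e:N\to M$ with $N\in\mathcal C$. A morphism $e\to e'$ is a pair $(j,g)$, with $j$ in $\mathcal C$ and $g\in\operatorname{Aut}(M)$, such that $ge=e'j$. We apply Thomason's homotopy colimit theorem [Th] to the two projections of $\mathcal D$.

The projection to $\operatorname{Aut}(M)$ has fibre equivalent to the directed poset of elementary submodels of cardinality at most $\lambda$. Hence $|\mathcal D|\simeq\mathbf B\operatorname{Aut}(M)$.

The projection to $\mathcal C$ exhibits $|\mathcal D|$ as a homotopy colimit, over $\mathcal C^{op}$, of the connected spaces $\mathbf B\operatorname{Aut}(M/N)$. In case (1) these spaces are acyclic, so $|\mathcal D|\to|\mathcal C|$ is an acyclic map.

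In case (2), the spectral sequence of the homotopy colimit gives isomorphisms on $H_1$ and $H_2$ for all local coefficient systems on $|\mathcal C|$. On fundamental groups the map is surjective, and its kernel is generated by the groups $\operatorname{Aut}(M/N)$. So the kernel is $\operatorname{Autf}(M)$. Taking coefficients in $\mathbb Z[\pi_1|\mathcal C|]$, we identify $H_1$ and $H_2$ of $\operatorname{Autf}(M)$ with those of the universal cover of $|\mathcal C|$. These are $0$ and $\pi_2|\mathcal C|$. ∎
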